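# Site percolation on plane triangulations: nonamenability, minimum degree six, and the threshold 1/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every nonamenable plane triangulation has site percolation threshold $p_c<1/2$, as conjectured by Benjamini and Schramm. We prove that every plane triangulation of minimum degree at least six has $p_c\le 1/2$, solving a problem of Angel, Benjamini and Horesh. Neither result assumes symmetry or bounded degrees. Benjamini and Schramm also conjectured that a weak isoperimetric inequality forces $p_c\le1/2$. We prove this in isoperimetric dimension at least $3.41$, and give counterexamples satisfying an isoperimetric inequality of any prescribed dimension below $2$. The main tool is a series inequality for monochromatic crossings of arbitrary planar graphs.

## 1. Introduction

A *plane triangulation* $G=(V,E)$ is the 1-skeleton of a locally finite simplicial complex homeomorphic to $\mathbb R^2$. Under $\mathbb P_p$, vertices are independently open with probability $p$ and closed otherwise. We say that $G$ *percolates at* $p$ if there is almost surely an infinite open cluster, and write $p_c(G)$ for the infimum of such $p$.

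Let $\partial A$ denote the external vertex boundary of $A$. With infima over finite nonempty sets, put
$$h(G)=\inf_A\frac{|\partial A|}{|A|},\qquad \operatorname{Dim}(G)=\sup\Big\{d\ge1:\inf_A\frac{|\partial A|}{|A|^{1-1/d}}>0\Big\}.$$
The graph is *nonamenable* if $h(G)>0$.

### The problems and previous results

Benjamini and Schramm [BS96, Conjecture 3] conjectured two things for bounded-degree plane triangulations. First, $h(G)>0$ should imply $p_c<1/2$. Second, $p_c\le1/2$ should follow from $\operatorname{Dim}(G)\ge2$, and even from $\operatorname{Dim}(G)>1$ or from $|\partial A|/\log|A|\to\infty$.

Benjamini [B] restated both problems, and conjectured that transient bounded-degree triangulations percolate at $1/2$. Angel, Benjamini and Horesh [ABH, Problem 4.2] asked whether minimum degree six implies $p_c\le1/2$.

To my knowledge, the best previous results are the following.

* **Nonamenable triangulations.** In general, $p_c\le1/(1+h(G))$ [BS96]. The inequality $p_c<1/2$ was known under symmetry assumptions such as transitivity [BS01]. For minimum degree seven it was proved by Haslegrave and Panagiotis [HP], and by Li [L1] using an embedded tree.
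* **Minimum degree six.** The best bound was $p_c\le2/3$ [HP].
* **Weak isoperimetry or transience.** Georgakopoulos and Panagiotis [GP] proved the bound $1/2$ for *bond* percolation. Their site bound tends to $1$ as the maximum degree grows. Peled [P] proved that transient bounded-degree triangulations percolate at $1-p_0$, for a very small universal $p_0>0$.

### New results

**Theorem 1.** For every $h>0$ there is $\varepsilon>0$ such that every plane triangulation with $h(G)\ge h$ has $p_c(G)\le\frac12-\varepsilon$.

**Theorem 2.** Every plane triangulation of minimum degree at least six has $p_c(G)\le\frac12$.

Theorem 2 is sharp, as the triangular lattice shows.

**Theorem 3.** Let $G$ be a plane triangulation.

(a) If $\operatorname{Dim}(G)\ge3.41$, then $G$ percolates at $1/2$.

(b) If $\operatorname{Dim}(G)\ge2$, or if $G$ is transient and has bounded degrees, then $G$ percolates at $6/7$.

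**Theorem 4.** For every $d<2$ there is a bounded-degree plane triangulation with $\operatorname{Dim}(G)\ge d$ and $p_c(G)>\frac12$.

Thus the nonamenable part of the Benjamini–Schramm conjecture is true, and its two weakest isoperimetric forms are false. We do not settle the bound $1/2$ for $2\le\operatorname{Dim}(G)<3.41$, or Benjamini's transience conjecture.

By [GHZ, L2], a connected, locally finite, properly embedded plane graph has infinitely many infinite clusters for $p_c<p<1-p_c$. Theorem 1 shows that this interval is nonempty for every nonamenable plane triangulation.

### Method

In Section 4 we follow Li [L1] in turning excess degree into an embedded tree. Li also uses barriers along some branches to isolate the clusters of other branches.

Li's tree is itself supercritical at $1/2$. The trees available under our hypotheses can be far too thin for that. We show that a thin tree still forces the *surrounding triangulation* to percolate, because a closed cycle must cross all its branches in series. More generally, any sufficiently spread-out random ray does so. A barrier argument resembling Li's then takes us strictly below $1/2$.

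Throughout, $o$ is a fixed vertex, and a *ray* is an infinite self-avoiding path. We use Harris's inequality, the zero-one law for the existence of an infinite cluster, and the following standard fact.

**(F)** If $A$ is a finite connected vertex set in a plane triangulation, then $\partial A$ contains a cycle surrounding $A$.

## 2. A series inequality

Fix an integer $k\ge2$. Let $a_1,a_2,\dots,b_1,b_2,\dots$ be independent and uniform in $\mathbb Z/k\mathbb Z$. Define
$$R=\min\{i+j:a_i=b_j\},\qquad \kappa=\kappa_k=\mathbb ER=2+\sum_{n\ge2}\mathbb P(R>n).$$

For $k=2$ and $n\ge2$, the event $R>n$ says that $a_1=\dots=a_{n-1}\ne b_1=\dots=b_{n-1}$. It has probability $2\cdot4^{1-n}$. For $k=7$ and $2\le n\le6$, conditioning on the $a_i$ gives $\mathbb P(R>n)\ge\prod_{i=1}^{n-1}(1-i/7)$. Hence
$$\kappa_2=\tfrac83,\qquad \kappa_7\ge2+\tfrac67+\tfrac{30}{49}+\tfrac{120}{343}+\tfrac{360}{2401}+\tfrac{720}{16807}>4.\tag{1}$$

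A *network* is a finite multigraph $H$ embedded in the sphere, with two terminals $x,y$ joined by a distinguished edge $e_0$ and by no other edge. The remaining vertices are *inner*. They receive independent uniform colours in $\mathbb Z/k\mathbb Z$.

A *crossing* is a simple $x$–$y$ path other than $e_0$. Crossings are *disjoint* if they share no inner vertex. For a set $U$ of inner vertices, a *$U$-crossing* is a crossing whose inner vertices lie in $U$ and all have the same colour. Let $T(H,U)$ be the maximum number of disjoint $U$-crossings. Let $t(H)$ be its expectation when $U$ consists of all inner vertices.

### Lowest crossings

Fix one side of $e_0$. A crossing $\pi$ forms a cycle with $e_0$. Call the complementary region on the chosen side *below* $\pi$, and the other region *above* $\pi$. Disjoint crossings are linearly ordered in this way. Their order can be read from the order of their edges at $x$, or at $y$. Write $U^\pi$ for the set of vertices of $U$ strictly above $\pi$.

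Suppose a $U$-crossing exists. The union of $e_0$ and all $U$-crossings is 2-connected. Its face on the chosen side of $e_0$ is therefore bounded by $e_0$ and a crossing $\gamma$. Every edge of the union between inner vertices joins equal colours, so $\gamma$ is a $U$-crossing. We call it the *lowest* one.

In any disjoint family of $U$-crossings, all but the first lie strictly above $\gamma$. Thus
$$T(H,U)=1+T(H,U^\gamma).\tag{2}$$

We have $\gamma=\pi$ exactly when $\pi$ is the only $U$-crossing in the closed region below $\pi$. This event depends only on the colours in that closed region, and is invariant under adding a constant to them. So, given $\gamma=\pi$, the colour of $\pi$ is uniform, and the colours in $U^\pi$ are still independent and uniform.

Iterating (2) gives $T(H,U)$ successive lowest crossings. *Given their number, their colours are independent and uniform.* This is the colour-switching argument of [ADA], in the form used in [AGMT].

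**Lemma 5 (series inequality).** Partition the vertices of $H$ into connected sets $A\ni x$ and $B\ni y$. Suppose no edge other than $e_0$ joins $x$ to $B$ or $y$ to $A$. Obtain $H_1$ by contracting $B$ to $y$, and $H_2$ by contracting $A$ to $x$. Then
$$t(H_1)+t(H_2)\ge\kappa\,t(H).$$

*Proof.* Put $T=T(H,U)$ and $T_i=T(H_i,U)$, where $U$ is intersected with the inner vertices of the relevant network. We prove $\mathbb E[T_1+T_2-\kappa T]\ge0$ by induction on $|U|$. The case $U=\varnothing$ is trivial.

Let $a_1,\dots,a_{T_1}$ and $b_1,\dots,b_{T_2}$ be the colours of the successive lowest crossings in $H_1$ and $H_2$. These networks have disjoint sets of inner vertices. So, given $(T_1,T_2)$, all these colours are independent and uniform. Let $\mathcal M$ be the event that some $a_i$ equals some $b_j$. On $\mathcal M$, let $R'\le T_1+T_2$ be the least value of $i+j$ for such a pair.

On $\mathcal E=\{T\ge1\}$, let $\gamma$ be the lowest $U$-crossing of $H$. Its segment up to its first visit to $B$ is a $U$-crossing $\gamma_1$ of $H_1$. As long as the successive lowest crossings of $H_1$ differ in colour from $\gamma$, they are disjoint from $\gamma_1$ and lie below it, so the sequence continues. Hence there is a first index $i\le T_1$ at which $a_i$ is the colour of $\gamma$, and there are $i-1$ disjoint $U$-crossings of $H_1$ below $\gamma_1$.

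Every $U^\gamma$-crossing of $H_1$ is disjoint from $\gamma_1$ and leaves $x$ above it. Therefore $T_1\ge i+T(H_1,U^\gamma)$. The same argument applies to $H_2$, using the order at $y$. Thus $\mathcal E\subseteq\mathcal M$, and on $\mathcal E$,
$$T_1+T_2\ge R'+T(H_1,U^\gamma)+T(H_2,U^\gamma).$$
Condition on $\gamma$, and use (2) and the induction hypothesis for $U^\gamma$. This gives
$$\begin{aligned}\mathbb E[T_1+T_2-\kappa T]&\ge\mathbb E\big[(R'-\kappa)1_{\mathcal E}+(T_1+T_2)1_{\mathcal E^c}\big]\\&\ge\mathbb E\big[(R'-\kappa)1_{\mathcal M}+(T_1+T_2)1_{\mathcal M^c}\big].\end{aligned}\tag{3}$$

Extend both colour sequences by fresh independent uniform colours, and define $R$ from the extended sequences. On $\mathcal M$ we have $R\le R'$. On $\mathcal M^c$ we have $R\le T_1+T_2+R''$, where $R''$ is defined from the fresh colours alone. The variable $R''$ is independent of the colouring and has mean $\kappa$. Hence
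$$\kappa=\mathbb ER\le\mathbb E\big[R'1_{\mathcal M}+(T_1+T_2+\kappa)1_{\mathcal M^c}\big].$$
This says that the last line of (3) is nonnegative. ∎

**Proposition 6.** Let $1<s<\log_2\kappa$. There is $C=C(k,s)$ with the following property. Suppose the inner vertices of a network have weights $m(v)\ge0$, and every crossing has total weight at least $r>0$. Then
$$t(H)\le C\sum_v (m(v)/r)^s.$$

*Proof.* Choose $\eta\in(0,\frac12)$ with $\kappa(\frac12-\eta)^s\ge1$, and put $C=\eta^{-s}$. We induct on the number of inner vertices. We may assume that a crossing exists and, after discarding other components, that $H-e_0$ is connected.

If some $v$ has $m(v)\ge\eta r$, delete it. This lowers $t(H)$ by at most one and the right side by at least one, so the induction hypothesis applies.

Otherwise, let $d(v)$ be the least weight of a path from $x$ to $v$ in $H-e_0$. The weight of $v$ is included, and terminals have weight zero. The set $A_0=\{d\le r/2\}$ is connected, and contains $x$ but not $y$. Let $B$ be the component of $y$ in $H-A_0$, and let $A$ be the complement of $B$. Then $A$ is connected, and every vertex of $A$ adjacent to $B$ lies in $A_0$.

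Form $H_1,H_2$ as in Lemma 5. Every vertex of $B$ has $d>r/2$ and weight less than $\eta r$, so every crossing of $H_1$ has weight at least $(\frac12-\eta)r$. Every crossing of $H_2$ extends to a crossing of $H$ at additional weight at most $r/2$, so it has weight at least $r/2$.

In particular, the non-adjacency hypothesis of Lemma 5 holds. Also both $H_i$ have inner vertices, so both have fewer than $H$. By Lemma 5 and induction,
$$t(H)\le\kappa^{-1}(\tfrac12-\eta)^{-s}\,C\sum_v(m(v)/r)^s\le C\sum_v(m(v)/r)^s.\qquad∎$$

## 3. Random rays obstruct monochromatic cycles

Let $G$ be a plane triangulation, coloured independently and uniformly with $k$ colours. Fix $1<s<\log_2\kappa_k$. For a random ray, write $\theta(v)$ for the probability that it contains $v$. Only the law of the ray will matter.

**Lemma 7 (five sectors).** Let $Q$ be finite and connected. Suppose a random ray starting in $Q$ has $\theta\le1/40$ outside $Q$. Let $\Lambda\supseteq Q\cup\partial Q$ be finite, with connected complement. Then $\Lambda\setminus Q$ has a deterministic partition into cyclically ordered sets
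$$L_0,W_0,L_1,W_1,\dots,L_4,W_4$$
with the following properties.

1. Each $L_i$ is the vertex set of a path from a neighbour of $Q$ to a neighbour of $V\setminus\Lambda$, and $\theta>0$ on $L_i$.
2. Every edge within $\Lambda\setminus Q$ has its endpoints in the same set or in cyclically consecutive sets.
3. Call a path in $W_i$ from a neighbour of $L_i$ to a neighbour of $L_{i+1}$ a *traversal* of $W_i$. There is $C_0=C_0(k,s)$ such that, for every $U\subseteq V$,
$$\mathbb P(W_i\text{ has a monochromatic traversal within }U)\le C_0\sum_{v\in W_i\cap U}\theta(v)^s.$$
4. Every cycle in $\Lambda\setminus Q$ surrounding $Q$ contains a traversal of $W_2$ or $W_3$.

*Proof.* Contract $Q$ to a vertex $\alpha$ and $V\setminus\Lambda$ to a vertex $\beta$. Embed the resulting finite planar graph in the sphere. Stop the ray on leaving $\Lambda$, and keep the part after its last preceding visit to $Q$. This gives a random $\alpha$–$\beta$ path.

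Approximate its law by rational probabilities with the same support. We obtain a list of $M$ paths, with $5\mid M$, such that each $v\in\Lambda\setminus Q$ lies on at most $2M\theta(v)$ of them.

Thicken vertices to discs and edges to bands. In each band draw disjoint directed strands, one for each use of that edge. At each disc other than those of $\alpha$ and $\beta$, equally many strands enter and leave. Join entering to leaving strands by disjoint chords. This can be done by repeatedly pairing two cyclically consecutive unpaired ends of opposite types.

Discard closed loops. There remain $M$ disjoint arcs crossing the annulus between the discs of $\alpha$ and $\beta$. The disc of $v$ meets at most $2M\theta(v)$ of them. Select every $(M/5)$-th arc in cyclic order. Each selected arc traces an $\alpha$–$\beta$ walk. Erase its loops, and let $L_i$ be the inner vertex set of the resulting path. This gives property 1.

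Consider a path $\pi$ in $\Lambda\setminus Q$, possibly a single vertex, that meets two of the $L_i$. Its discs and bands form a connected subset of the annulus meeting two selected arcs. This subset therefore meets at least $M/5$ arcs, and each of those passes through a disc of $\pi$. Thus
$$\sum_{v\in\pi}\theta(v)\ge\tfrac1{10}.\tag{4}$$
In particular, the $L_i$ are pairwise disjoint and non-adjacent. The five paths cut the sphere into five regions. Label the paths cyclically, and let $W_i$ consist of the vertices strictly between $L_i$ and $L_{i+1}$. Property 2 follows.

By (4), every traversal has $\theta$-weight at least $\frac1{10}-\frac2{40}=\frac1{20}$. Form a network with inner vertices $W_i\cap U$ by contracting $L_i$ and $L_{i+1}$ to terminals and drawing $e_0$ through $\alpha$. Proposition 6 with $m=\theta$ gives property 3.

Finally, $Q\cup L_i\cup(V\setminus\Lambda)$ is infinite and connected, so a cycle as in property 4 meets every $L_i$. A minimal subpath from $L_3$ to $L_2\cup L_4$ contains the required traversal. ∎

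Since $G$ is one-ended, sets $\Lambda$ as above exhaust $V$. Under the hypotheses of Lemma 7, we therefore have
$$\mathbb P(\text{a monochromatic cycle in }U\setminus Q\text{ surrounds }Q)\le C_0\sum_{v\in U\setminus Q}\theta(v)^s.\tag{5}$$
By (F) and independence, for any finite connected $Q$,
$$\mathbb P_p(Q\text{ lies in an infinite open cluster})\ge p^{|Q|}\,\mathbb P_p(\text{no closed cycle in }V\setminus Q\text{ surrounds }Q).\tag{6}$$

**Corollary 8.** If some random ray has $\sum_v\theta(v)^s<\infty$, where $1<s<\log_2\kappa_k$, then $G$ percolates at $1-1/k$.

*Proof.* Declare one colour closed. Take $Q$ so large that $\theta\le1/40$ outside $Q$ and the right side of (5), with $U=V$, is less than one. Apply (6). ∎

In the next two sections we take $k=2$ and $s=7/5<\log_2(8/3)$.

## 4. Minimum degree six: proof of Theorem 2

Fix $p>1/2$. Closed vertices in the triangular lattice are then subcritical, with exponential decay [K]. That is, for some $c>0$, the probability of a closed path from a given vertex to distance $n$ is at most $e^{-cn}$.

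### Layers

Let $S_n$ be the set of vertices at distance $n$ from $o$. Neighbours of a vertex in the preceding layer are its *parents*, and those in the next layer are its *children*. For $n\ge1$, we have the following familiar description.

* $S_n$ induces a cycle, and each of its vertices has one or two parents.
* The children of $v\in S_n$ form an interval of $S_{n+1}$, of size $\deg v-2-\#\{\text{parents of }v\}\ge2$.
* These intervals occur in the cyclic order of $S_n$. Consecutive intervals share one endpoint, and there are no other overlaps.

To verify this, build an abstract triangulation with an orientation-preserving simplicial map to $G$, starting from the star of $o$. At each stage, attach a triangle with a new apex to each boundary edge. Then complete the fan at each old boundary vertex to a copy of the star of its image. This is possible because the vertex has at most two parents and its image has degree at least six. The resulting triangulated plane has the stated layers. Its map to $G$ is an isomorphism on every star, hence a covering. Since the plane is simply connected, the map is an isomorphism.

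Call a vertex *single* or *double* according to its number of parents. A single vertex has at least three children, and so has a single child. Thus every single vertex starts an outward ray of single vertices.

Fix a ray $\Gamma$ consisting of $o$ followed by such a ray. No vertex outside $\Gamma$ has a child on $\Gamma$. Deleting $\Gamma$ orders each layer linearly, and passing to children weakly preserves this order.

### Flat triangles

Let $w$ be double. Let $r=r(w)\in\{0,1,\dots,\infty\}$ be the first generation of its descendants containing a vertex of degree at least seven, where $w$ is generation zero.

A double vertex of degree six has exactly two children, both double. Hence generations $0,\dots,r$ consist of double vertices, and form a piece of the triangular lattice:
$$\Delta(w)=\{(i,j)\in\mathbb Z^2:i,j\ge0,\ i+j\le r\}.$$
Put $\rho(i,j)=\min(i,j,r-i-j)$. A vertex with $\rho\ge1$ has exactly its six lattice neighbours in $G$.

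A cycle surrounding $o$ meets $\Gamma$, so it is not contained in $\Delta(w)$. Therefore
$$\mathbb P_p(v\text{ lies on a closed cycle surrounding }o)\le e^{-c\rho(v)}\qquad(v\in\Delta(w)).\tag{7}$$

Suppose $r(w)=\infty$ for some $w$. Take the ray $(0,0),(1,0),(1,1),(2,1),\dots$ in $\Delta(w)$. The bounds (7) are summable along it. Every cycle surrounding a connected set $Q\ni o,w$ meets this ray outside $Q$. Taking $Q$ large, (6) shows that $G$ percolates at $p$. We may therefore assume that every $r(w)$ is finite.

### The tree

Given a double vertex $w$, choose $y$ of degree at least seven in generation $r(w)$. Choose three consecutive children $u_0,u,u_1$ of $y$. The middle child $u$ is single. Let $w_i$ be the common child of $u_i$ and $u$, for $i=0,1$. Both $w_i$ are double.

An outward ray of single vertices from $u$ passes strictly between $w_0$ and $w_1$, and contains no descendant of either. By order preservation, $w_0$ and $w_1$ have disjoint sets of descendants.

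Join $w$ to $y$ by a simple lattice path $\pi$ in $\Delta(w)$. Choose it within bounded distance of the two straight segments joining $w$ and $y$ to the centre of this equilateral triangle. The function $\rho$ is concave and equals $r/3$ at the centre. So at distance $\ell$ from $w$ or $y$ along the corresponding segment, $\rho\ge\ell/3$. Consequently, for an absolute constant $C$,
$$|\{v\in\pi:\rho(v)\le n\}|\le C(n+1)\qquad(n\ge0).\tag{8}$$
Attach the paths $y,u_i,w_i$, and repeat the construction from $w_0$ and $w_1$.

Starting from any double vertex, this constructs an embedded subdivided binary tree. Index its paths $\pi_\sigma$ by finite binary words $\sigma$. Choose a random ray in the tree by tossing a fair coin at each branch point. Then $\theta\le2^{-|\sigma|}$ on $\pi_\sigma$ and on the two attached vertices $u_0,u_1$.

For a constant $A$, let
$$Z=\bigcup_\sigma\{v\in\pi_\sigma:\rho(v)>A(|\sigma|+1)\},\qquad U=V\setminus Z.$$
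By (8), if $A$ is large enough, then
$$\sum_{v\in Z}e^{-c\rho(v)}\le C'\sum_{j\ge0}2^je^{-cA(j+1)/2}<\infty,$$
$$\sum_{v\in U}\theta(v)^s\le C'\sum_{j\ge0}2^j(j+1)2^{-js}<\infty.$$

Let $Q$ be a large finite connected set containing $o$, the root of the tree, and all vertices with $\theta>1/40$. A closed cycle surrounding $Q$ either meets $Z\setminus Q$ or lies in $U\setminus Q$. Bound the first possibility by (7). The second is no more likely at $p$ than at $1/2$, so (5) applies to it. The total probability is at most
$$\sum_{v\in Z\setminus Q}e^{-c\rho(v)}+C_0\sum_{v\in U\setminus Q}\theta(v)^s.$$
This tends to zero as $Q\uparrow V$. By (6), $G$ percolates at $p$. ∎

## 5. Nonamenability: proof of Theorem 1

We show that at $p=1/2$ the cluster of $o$ is infinite with probability bounded below, and that finite clusters have exponential tails. We then perturb $p$. All constants in this section depend only on $h$. Put
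$$\lambda=\frac1{1+h},\qquad a=\frac{1-\lambda}2.$$

### Step 1: a spreading Markov chain

As in [BS97], we turn expansion into a flow. Every finite $A$ satisfies $\lambda|A\cup\partial A|\ge|A|$. By max-flow min-cut on finite sets and compactness, there is a Markov kernel $\Pi$ such that $\Pi(v,\cdot)$ is supported on $v$ and its neighbours, and $\sum_v\Pi(v,w)\le\lambda$ for every $w$. Hence
$$\sum_v\Pi^n(v,w)\le\lambda^n.\tag{9}$$
In particular, the chain almost surely visits each vertex finitely often.

For finite $S$ and $w\in S$, let $e_S(w)$ be the probability that the chain from $w$ avoids $S$ at all positive times. Decomposing at the last visit to $S$ gives
$$|S|=\sum_{v,w\in S}\sum_{n\ge0}\Pi^n(v,w)e_S(w)\le\frac1{2a}\sum_{w\in S}e_S(w).$$
It follows that
$$|\{w\in S:e_S(w)\ge a\}|\ge a|S|.\tag{10}$$

Call $v\notin S$ *exposed for $S$* if the chain from $v$ avoids $S$ with probability at least $a$.

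**Lemma 9.** There is $N=N(h)$ with the following property. If $v$ is exposed for $S$, there are a connected set $Q\ni v$ and a random ray from $v$, both avoiding $S$, such that
$$|Q|\le N,\qquad \theta\le\tfrac1{40}\text{ outside }Q,\qquad C_0\sum_{w\notin Q}\theta(w)^{7/5}\le\tfrac18.$$

*Proof.* Condition the chain to avoid $S$, and erase its loops. Then $\theta(w)\le a^{-1}\sum_n\Pi^n(v,w)$. By (9), the probability vector $\Pi^n(v,\cdot)$ has $\ell^{6/5}$ norm at most $\lambda^{n/6}$. Hence $\sum_w\theta(w)^{6/5}\le C_1(h)$.

Choose $\delta\in(0,1/40]$ with $C_0C_1\delta^{1/5}\le1/8$. It suffices for $Q$ to contain all vertices with $\theta>\delta$. There are at most $C_1\delta^{-6/5}$ of these.

Choose $n_0$ with $a^{-1}\sum_{n>n_0}\lambda^n<\delta$. The conditioned chain reaches each such vertex by time $n_0$ with positive probability. So each is joined to $v$ by a path of length at most $n_0$ avoiding $S$. Let $Q$ be the union of these paths. ∎

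Let $K$ be the open cluster of $o$, and let $D=\{|K|<\infty\}$. Apply Lemma 9 with $S=\varnothing$ and $v=o$. By (5) and (6),
$$\mathbb P_{1/2}(D)\le1-2^{-N-1}.\tag{11}$$

### Step 2: isolating a sector

**Lemma 10.** Let $S\ni o$ be finite and connected, and fix the states on $S$. Suppose $v$ is exposed for $S$ and adjacent to the open cluster of $o$ in $S$. Take $Q$ from Lemma 9. Then, conditionally on the states in $S$,
$$\mathbb P_{1/2}(D\mid Q\text{ all open})\le\tfrac14\,\mathbb P_{1/2}(D\mid Q\text{ all closed}).$$

*Proof.* Probabilities in this proof refer to the states outside $S\cup Q$. Apply Lemma 7 with a large $\Lambda\supseteq S$. The set $S$ is connected and $\theta=0$ on it, so it lies in a single sector. Relabel cyclically so that $S\subseteq W_0$. Property 4 is unaffected, since its proof applies to any cyclic labelling.

Let $K^0$ and $K^1$ be the clusters of $o$ when $Q$ is forced closed and open, respectively. Put $D^j=\{K^j\cup\partial K^j\subseteq\Lambda\}$. These events are decreasing, and $D^1\subseteq D^0$.

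Let $X$ be the event that $W_1$ or $W_4$ has an open traversal. Let $Y$ be the event that $W_2$ or $W_3$ has a closed traversal. Neither depends on the states in $S\cup Q$. By Lemmas 7 and 9, each has probability at most $1/8$.

Let $F\subseteq D^0$ be the event that, in addition, $K^0\cup\partial K^0$ avoids $W_2\cup W_3$. This event does not depend on the states in $W_2\cup W_3$, so it is independent of $Y$.

On $D^0\setminus X$, the cluster $K^0$ cannot reach $L_2$ or $L_4$. Hence $D^0\setminus X\subseteq F$. Since $Q\subseteq K^1$, fact (F) and property 4 give $D^1\subseteq Y$. By Harris's inequality and independence,
$$\mathbb P(D^1)\le\mathbb P(D^0\cap X)+\mathbb P(F\cap Y)\le\tfrac18\mathbb P(D^0)+\tfrac18\mathbb P(D^0).$$
Let $\Lambda\uparrow V$. ∎

### Step 3: exponential tails at 1/2

Explore $K$ as follows. First reveal $o$. Given the revealed set $S_t$, choose the first unrevealed vertex $v$, in a fixed enumeration, adjacent to the open cluster of $o$ in $S_t$. Stop if there is none.

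If $v$ is exposed for $S_t$, reveal the whole set $Q$ of Lemma 9 and call the step *good*. Otherwise reveal only $v$. The sets $S_t$ are connected.

Let $M_t$ be the conditional probability of $D$ after $t$ steps, and let $g_t$ count the good steps so far. Then $M_t$ is a martingale.

At a good step, the outcomes "$Q$ all closed" and "$Q$ all open" each have probability at least $2^{-N}$. The first gives $M_{t+1}$ a value $z\ge M_t$, by monotonicity. The second gives a value at most $z/4$, by Lemma 10. So the conditional variance of $\sqrt{M_{t+1}}$ is at least $2^{-N-3}M_t$. Its conditional mean is therefore at most $b\sqrt{M_t}$, where
$$b=(1-2^{-N-3})^{1/2}<1.$$
Using Jensen's inequality at the other steps, we see that $b^{-g_t}\sqrt{M_t}$ is a supermartingale.

On $D$ the exploration stops, with $M_t=1$. If $g$ is the total number of good steps, Fatou's lemma gives $\mathbb E_{1/2}[b^{-g}1_D]\le1$.

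On $D$, let $S$ be the final revealed set. Suppose $w\in S\setminus\{o\}$ has $e_S(w)\ge a$. Then $w$ was exposed for the set revealed before it, so it was revealed in a good step. By (10), $a|S|\le1+Ng$.

Put $n(K)=|K\cup\partial K|$, with $n(K)=1$ if $o$ is closed. Since $n(K)\le|S|$ on $D$, we obtain
$$\mathbb P_{1/2}(n(K)=n)\le b^{(an-1)/N}\qquad(1\le n<\infty).\tag{12}$$

### Step 4: perturbation

Each finite value of $K$ prescribes the states of exactly $n(K)$ vertices. Changing $p$ from $\frac12$ to $\frac12-\varepsilon$ multiplies its probability by at most $(1+2\varepsilon)^{n(K)}$. By (11) and (12),
$$\mathbb P_{1/2-\varepsilon}(D)\le1-2^{-N-1}+\sum_{n\ge1}\big((1+2\varepsilon)^n-1\big)b^{(an-1)/N}.$$
By dominated convergence, the sum tends to zero with $\varepsilon$. Thus the right side is less than one for some $\varepsilon=\varepsilon(h)>0$. ∎

## 6. Isoperimetric dimension: proof of Theorem 3

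The next lemma is an $\ell^s$ version of standard vertex extremal length arguments; compare [HS].

**Lemma 11.** Suppose $|\partial A|\ge c|A|^{1-1/d}$ for all finite $A$, where $c>0$ and $d>1$. If $s>d/(d-1)$, then some random ray from $o$ has $\sum_v\theta(v)^s<\infty$.

*Proof.* Let $s'$ be the conjugate exponent of $s$. Take finitely supported weights $m\ge0$ with $\|m\|_{s'}=1$. Let $d_m(v)$ be the least weight of a path from $o$ to $v$, endpoints included, and put $B(r)=\{d_m\le r\}$. If $w\in\partial B(r)$, then
$$r<d_m(w)\le r+m(w).\tag{13}$$

Let $I_n$ be the interval of $r$ for which $n\le|B(r)|<2n$. Put $B^*=\bigcup_{r\in I_n}B(r)$, so that $|B^*|<2n$. Put $\beta_n=\frac c2n^{1-1/d}$. For each $r\in I_n$, one of two cases holds.

* At least $\beta_n$ vertices of $\partial B(r)$ lie in $B^*$. By (13) and Hölder's inequality, the set of such $r$ has measure at most $\beta_n^{-1}\sum_{B^*}m\le(2n)^{1/s}/\beta_n$.
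* At least $\beta_n$ vertices of $\partial B(r)$ lie outside $B^*$. One of them has weight at most $\beta_n^{-1/s'}$. Then (13) gives $\sup I_n\le r+\beta_n^{-1/s'}$.

Thus $|I_n|\le(2n)^{1/s}/\beta_n+\beta_n^{-1/s'}$, which is summable over $n=1,2,4,\dots$. Since $m(o)\le1$, the set $B(C)$ is infinite for some constant $C$ independent of $m$.

Now fix a finite $\Lambda\ni o$. Among random self-avoiding paths from $o$ stopped on leaving $\Lambda$, choose one minimising $\sum\theta^s$. Mixing its law with a point mass and differentiating shows that every such path $\pi$ satisfies
$$\sum_{v\in\pi}\theta(v)^{s-1}\ge\sum_v\theta(v)^s.$$
Take $m=(\theta/\|\theta\|_s)^{s-1}$. Then $\|m\|_{s'}=1$, and every path from $o$ that leaves $\Lambda$ has weight at least $\|\theta\|_s$. Hence $\|\theta\|_s\le C$. Take a subsequential limit of these path laws as $\Lambda\uparrow V$, and apply Fatou's lemma. ∎

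For part (a), put $s_2=\log_2(8/3)$. Then $s_2/(s_2-1)=3.4094\ldots<3.41$. So we can choose $d<\operatorname{Dim}(G)$ and $s$ with $d/(d-1)<s<s_2$. Apply Lemma 11 and Corollary 8 with $k=2$.

For part (b), (1) gives $\log_2\kappa_7>2$. If $\operatorname{Dim}(G)\ge2$, the same argument works with $k=7$.

A transient graph has a random ray whose edge-traversal probabilities are square summable [LP, Chapters 2–3]. With bounded degrees, this gives $\sum\theta^2<\infty$. Corollary 8 applies with $k=7$ and $s=2$. ∎

## 7. Counterexamples: proof of Theorem 4

Fix $n\ge2$. Constants in this section may depend on $n$.

### Long graphs that are crossed below 1/2

Let $J$ be the $n\times n$ rhombus of the triangular lattice, with two extra vertices $u,u'$ joined to all vertices of its left and right sides, respectively. It has between $n^2$ and $3n^2$ edges.

By Hex duality, at density $1/2$ a closed path joins $u$ to $u'$, endpoints included, with probability $1/8$. Choose $q\in(\frac14,\frac12)$ such that this probability is at least $3/32$ when vertices are closed with probability $q$. From now on we use this closed density.

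Let $b$ be the least integer with $3n^2(15/16)^b\le1/32$. Put
$$N=b|E(J)|,\qquad D=\frac{\log N}{\log n}.$$
Then $N\ge2(n+1)^2$ and $D>2$. Since $b=O(\log n)$, we have $D\to2$ as $n\to\infty$.

We define plane graphs $Y_j$, each with two terminals of degree one. Let $Y_0$ be a path with three edges. To form $Y_{j+1}$, replace each edge of $J$ by $b$ parallel copies of $Y_j$, identifying their terminals with the endpoints of that edge. Then attach new terminals to $u$ and $u'$ by pendant edges. Degrees are bounded uniformly in $j$, and all bounded faces are bounded by cycles.

Let $x_j$ be the probability that the terminals of $Y_j$ are joined by a path whose inner vertices are closed. Then $x_0=q^2\ge1/16$. If $x_j\ge1/16$, a union bound over the edges of $J$ gives
$$x_{j+1}\ge\tfrac3{32}-3n^2(15/16)^b\ge\tfrac1{16}.$$
So $x_j\ge1/16$ for all $j$.

The terminals of $Y_j$ are at distance at least $n^j$. The two boundary paths between them have length $\ell_j$, where $\ell_0=3$ and $\ell_{j+1}=(n+1)\ell_j+2$. Hence $\ell_j\le4(n+1)^j$.

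Define the *mass* of a face to be the square of its perimeter. The total mass $\mu_j$ of the bounded faces of $Y_j$ satisfies $\mu_{j+1}\le N\mu_j+N(3\ell_j)^2$. Since $N\ge2(n+1)^2$, it follows that $\mu_j\le CN^j$.

### The triangulation

Draw a two-sided infinite path $(z_i)_{i\in\mathbb Z}$ along the horizontal axis. For each $j\ge1$, join $z_{-j}$ to $z_j$ by two copies of $Y_j$, one above and one below the axis. Draw them so that they surround all earlier copies. Call the resulting plane graph $X$.

Fill each face of perimeter $\ell$ with a triangulation of the regular $\ell$-gon of unit side length. Use no new boundary vertices and no chords, and keep all angles and edge lengths between positive absolute constants. Concentric rings of vertices at roughly unit spacing give such a triangulation, with $O(\ell^2)$ triangles. The result is a bounded-degree plane triangulation $G$.

For each $j$, the two copies of $Y_j$ joining $z_{-j}$ to $z_j$ contain, with probability at least $q^2/256$, a closed cycle surrounding all earlier copies. These events are independent, so infinitely many occur almost surely. Therefore
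$$p_c(G)\ge1-q>\tfrac12.$$

### Isoperimetry

We first show that a cycle of length $\ell$ in $X$ encloses mass at most $C\ell^D$.

Suppose the cycle lies in a copy of some $Y_j$, at any level of the construction, and take $j$ minimal. It must pass from terminal to terminal through a constituent copy of $Y_{j-1}$. Thus $\ell\ge n^{j-1}$, and the enclosed mass is at most $\mu_j\le C\ell^D$.

Otherwise, let $j$ be the largest index for which the cycle uses an edge of one of the two copies joining $z_{-j}$ to $z_j$. It passes through that copy from terminal to terminal, so $\ell\ge n^j$. The enclosed mass is at most $2\sum_{i\le j}(\mu_i+9\ell_i^2)\le CN^j\le C\ell^D$.

Now take a cycle of length $\ell$ in $G$. If it lies in one filled face, it encloses $O(\ell^2)$ triangles by Euclidean geometry. Otherwise it consists of edges of $X$ and excursions into filled faces.

The endpoints of an excursion of length $m$ are joined along the boundary of its face by a path of length $O(m)$. Together, the excursion and this path enclose $O(m^2)$ triangles. Replace every excursion in this way, and count edges modulo two. We obtain an even subgraph of $X$ with $O(\ell)$ edges, which is an edge-disjoint union of cycles.

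Enclosed sets of triangles add modulo two. Since $D>2$, the original cycle encloses at most $C\ell^D$ triangles, and hence at most $3C\ell^D$ vertices.

Finally, let $A$ be finite, with components $A_i$. By (F), $|A_i|\le C|\partial A_i|^D$. Since degrees are bounded, $\sum_i|\partial A_i|\le C|\partial A|$. Hence $|A|\le C|\partial A|^D$, and so
$$\operatorname{Dim}(G)\ge\frac D{D-1}.$$
The right side tends to $2$ as $n\to\infty$. ∎
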